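\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}\newcommand{\fC}{\mathfrak C}
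\newcommand{\fE}{\mathfrak E}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\red}{\mathrm{red}}
\newcommand{\DR}{\widehat{\mathrm{DR}}}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Crit}{Crit}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\re}{Re}

\title{A degeneration formula for DT4 invariants of projective fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a degeneration formula for the DT4 invariants of Hilbert schemes of curves, valid for every projective Calabi--Yau simple degeneration of fourfolds. As proposed by Cao--Leung, the contributions of the two components are paired through the vanishing cycle cohomology of a moduli space on the double divisor. Earlier formulae for Hilbert schemes were limited to canonical bundles of threefolds, and assumed either a global critical chart or Joyce's conjecture. Our main tool is a smooth cover of a $(-1)$-shifted symplectic scheme which is a global critical locus and whose pullback on rational cohomology has a multiplicative retraction. The required orientations come from a moving lemma.
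\end{abstract}

\tableofcontents

\section{Introduction}

Curves on a variety can often be counted by breaking the variety into simpler pieces. A \textit{degeneration formula} recovers the invariants of the general fibre from \textit{relative invariants} of these pieces. For ideal sheaves on threefolds, such a formula was proved by Li--Wu \cite{LW}.

This paper treats Calabi--Yau fourfolds, whose virtual classes were constructed in \cite{BJ,OT1}. Cao--Leung \cite{CL} proposed that the relative invariants of a fourfold with an anticanonical divisor lie in the Donaldson--Thomas cohomology of the divisor and are glued by pairing them there. They worked out special cases. We prove a formula of this shape for Hilbert schemes of curves on all projective Calabi--Yau simple degenerations.

\subsection{Curves on Degenerations}

\subsubsection{}\label{s:setting}
Fix a smooth connected projective threefold $D$ with a volume form $\Omega_D$. A \textit{log CY pair} $(Y,D)$ is a smooth projective fourfold containing $D$ as an anticanonical divisor. It has a unique logarithmic volume form with residue $\Omega_D$. Let
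\[ L_{\beta,n}(Y)\longrightarrow \Hilb^d(D),\qquad d=\beta\cdot D, \]
be the Li--Wu stack of stable subschemes $Z$ of expansions of $(Y,D)$ with curve class $\beta$ and $\chi(\cO_Z)=n$, with its restriction map.

A \textit{CY simple degeneration} is a flat projective morphism from a smooth fivefold $\cX$ to a smooth connected pointed curve, smooth away from $0$, with a trivialization of its relative canonical bundle, whose special fibre is a transverse union $Y_-\cup_DY_+$ of two log CY pairs. We scale the trivialization to agree with the logarithmic form of $Y_-$.

\subsubsection{}
Fix a polarization of $\cX$ and integers $b,n$. Let $\cM$ be the Li--Wu stack of stable subschemes of degree $b$ and Euler characteristic $n$ on expansions of the fibres. Its fibre $\cM_t$ over $t\neq0$ is the Hilbert scheme of $X_t$. A \textit{splitting} is a tuple $\eta=(\beta_-,n_-,\beta_+,n_+)$ with
\[ \beta_\pm\cdot D=d,\qquad \deg\beta_-+\deg\beta_+=b,\qquad n_-+n_+-d=n. \]
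Writing $L_\pm=L_{\beta_\pm,n_\pm}(Y_\pm)$, there are closed embeddings
\[ \cM_0\xleftarrow{\ j_\eta\ }\cM_\eta:=L_-\times_{\Hilb^d(D)}L_+\xrightarrow{\ \iota_\eta\ }L_-\times L_+ . \]

\subsubsection{}
Cao--Zhao--Zhou \cite{CZZ} constructed shifted symplectic and Lagrangian structures on these stacks. They proved a degeneration formula when $\cX$ is the canonical bundle of a degeneration of threefolds and the derived Hilbert scheme of $D$ is a global critical locus. They left open whether the stacks are orientable in general \cite[\S1.4]{CZZ}.

Liu \cite{Liu} allowed normal crossings, again for canonical bundles of threefolds. His formula for curves rests on a family version of Joyce's conjecture on Lagrangian classes \cite{JS,ABB}. A proof of the cases he needs has been announced by Khan--Kinjo--Park--Safronov. We do not use this conjecture.

\subsection{Degeneration Results}

\subsubsection{}\label{t:or}
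The first result makes the virtual class of the family exist.

\begin{theorem}[Orientations]
The stack $\cM$ has a canonical orientation relative to the stack of expansions. The derived scheme $\Hilb^d(D)$ and its Lagrangians $L_{\beta,n}(Y)$ also have canonical orientations. The two orientations induced on $\cM_\eta$ agree up to a sign depending only on $n_-,n_+,d$.
\end{theorem}

Canonical orientations for stable pairs on smooth fourfolds and their families were constructed by Karpov \cite{Kar} using excision. Our construction is different and includes singular fibres and boundary divisors.

We obtain a class $[\cM]^\vir$. Its Gysin restriction $i_t^![\cM]^\vir$ to a smooth fibre is the Oh--Thomas class $[\cM_t]^\vir$.

\subsubsection{}\label{t:main}
Our main theorem computes the restriction to the special fibre.

\begin{theorem}[Degeneration formula]
Fix $(D,\Omega_D)$. For each $d$ there is an orientation of the d-critical locus $\Hilb^d(D)$, with perverse sheaf $\varphi$ and cohomology $\cH_d^*=H^*(\Hilb^d(D),\varphi)$, together with
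\begin{itemize}
\item an element $\delta_d\in\cH_d^*\otimes\cH_d^*$ of degree zero, and
\item linear maps $\Phi^\pm_{Y,\beta,n}\colon\cH_d^j\to H_{2n-d-j}\big(L_{\beta,n}(Y)\big)$ for all log CY pairs $(Y,D)$ and all $\beta,n$ with $\beta\cdot D=d$,
\end{itemize}
such that the following holds for every CY simple degeneration with double divisor $D$:
\begin{align}
i_0^![\cM]^\vir&=\sum_\eta j_{\eta*}[\cM_\eta]^\vir,\label{e:main1}\\
\iota_{\eta*}[\cM_\eta]^\vir&=\varepsilon_\eta\,\big(\Phi^-_{Y_-,\beta_-,n_-}\otimes\Phi^+_{Y_+,\beta_+,n_+}\big)(\delta_d)\quad\text{in }H_{2n}(L_-\times L_+).\label{e:main2}
\end{align}
Here $\varepsilon_\eta=\pm1$ depends only on $n_-,n_+,d$.
\end{theorem}

\begin{corollary}
Let $\xi\in H^*(\cM)$ satisfy $j_\eta^*\xi=\iota_\eta^*\xi_\eta$ for classes $\xi_\eta\in H^*(L_-\times L_+)$. Then for $t\ne0$,
\[ \int_{[\cM_t]^\vir}\xi=\sum_\eta\varepsilon_\eta\,\big\langle\xi_\eta,(\Phi^-_{Y_-,\beta_-,n_-}\otimes\Phi^+_{Y_+,\beta_+,n_+})(\delta_d)\big\rangle . \]
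\end{corollary}

Tautological and descendent insertions coming from $\cX$ are of this kind, by the sequence $0\to\cO_Z\to\cO_{Z_-}\oplus\cO_{Z_+}\to\cO_{Z\cap D}\to0$.

\subsubsection{}
\begin{remark}
The data $\delta_d$ and $\Phi^\pm$ are constructed from auxiliary choices, chiefly a cover of $\Hilb^d(D)$ which is chosen once and serves all $Y$. The pairings \eqref{e:main2} do not depend on these choices. We do not prove that the individual maps are independent of them, and we do not compare them with the announced Lagrangian classes. We also leave the signs $\varepsilon_\eta$ unevaluated.
\end{remark}

\subsection{General Methods}

\subsubsection{}
A Lagrangian in a global critical locus $\Crit(f)\subset W$ is $(-2)$-shifted symplectic over $W$. This is the basis of \cite{CZ,CZZ}; see also \cite{Par2}. To use it for a general $M$, one would like to replace $M$ by a Jouanolou device \cite{Jou}, that is, an affine bundle with affine total space. Such a replacement was used to construct symmetric obstruction theories in \cite{KLT} for threefolds and in \cite{BKLT} for fourfolds.

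Affineness produces a function $f$, but does not make its Hessian nondegenerate. The corresponding obstruction for generating functions is due to Giroux \cite{Gir}, and the role of quadratic bundles in the choice of a critical chart is explained in \cite{HHR}. In \S\ref{sec:device} we therefore adjoin all choices of a nondegenerate Hessian. The fibres of the resulting cover approximate $BSO$. Setting their Pontryagin classes to zero gives a retraction which takes the place of homotopy invariance.

\subsubsection{}
In \S\ref{sec:gluing} we extend Park's virtual pullback from cycles in $\{f=0\}$ to chains in $\{\re f\ge0\}$. For this we take the real half of the obstruction bundle, as in \cite{BJ,OT2}. The Thom--Sebastiani theorem then splits the diagonal of $W$, and we get a gluing theorem for abstract Lagrangians. Sections \ref{sec:background} and \ref{sec:or} verify its hypotheses for Hilbert stacks, and \S\ref{sec:deg} concludes.

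\subsection{Notation and Conventions}

\subsubsection{}\label{s:conv}
We work over $\bC$. Chow groups, homology and constructible sheaves have rational coefficients, and functors are derived. Topological notions applied to a derived stack refer to its classical truncation. We write $\omega_S$ for the topological dualizing complex of $S$, also after pushforward to a space containing $S$ as a closed subset. Tangent and cotangent complexes are denoted by $\bT$ and $\bL$.

Identities between determinant lines involve Koszul signs and normalizing constants. A nonzero constant is \textit{universal} if it depends only on the ranks of the complexes involved. We write $\doteq$ for equality up to a universal constant. Between orientations, such a constant is a sign. Orientations form $\mu_2$-torsors, so it is enough to give them on reduced truncations.

\section{Rational Jouanolou Devices}\label{sec:device}

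\subsection{Exact Forms and Lagrangians}

\subsubsection{}
For a morphism $Z\to B$ of derived stacks, let $\DR(Z/B)$ be the Hodge-completed de Rham complex, and put
\[ \cP(Z/B)=\DR(Z/B)/F^2=\operatorname{fib}\big(R\Gamma(\cO_Z)\to R\Gamma(\bL_{Z/B})\big). \]
Points and paths in a complex are those of the associated space. The connecting map $\cP\to F^2[1]$ sends a point to a closed $(-1)$-shifted $2$-form \cite{PTVV}, and sends functions on $B$ canonically to zero. A path in $\cP(Z/B)$ from $u\in\cO(B)$ to $0$ therefore gives a closed $(-2)$-shifted $2$-form. Such a path is a \textit{$u$-locked} form in the sense of Park \cite{Par2}.

\subsubsection{}\label{s:M}
In \S\S\ref{sec:device}--\ref{sec:gluing} we fix:
\begin{itemize}
\item a derived scheme $M$ with a closed immersion into a projective space $\bP$;
\item a point $\theta\in\cP(M/\bC)$ whose $2$-form is $(-1)$-shifted symplectic and whose underlying function vanishes on $M_\red$;
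\item a line bundle $\cN$ on $M_\red$ with an isomorphism $\cN^{2}\cong\det\bT_M$.
\end{itemize}
The point $\theta$ induces the d-critical structure of \cite[Theorem 6.6]{BBJ} on the truncation, and $\cN$ shows that it is orientable.

\subsubsection{}\label{d:lag}
\begin{definition}
Let $B$ be smooth and $u\in\cO(B)$. A \textit{$u$-Lagrangian over $B$} is a morphism $L\to M\times B$ with a path $\theta\simeq u$ in $\cP(L/B)$ whose induced isotropic structure over $B$ is Lagrangian. It comes with an isomorphism $(\det\bT_{L/B})^2\cong\det\bT_M$. An \textit{orientation} is an isomorphism $\det\bT_{L/B}\cong\cN$ with this square.
\end{definition}

If $L_i$ is a $u_i$-Lagrangian over $B$ for $i=1,2$, concatenating the paths makes
\[ L_1\cap L_2:=L_1\times_{M\times B}L_2 \]
a $(u_1-u_2)$-locked $(-2)$-shifted symplectic fibration over $B$ \cite{PTVV}. Orientations of the $L_i$ trivialize
$\det\bT_{L_1\cap L_2/B}=\det\bT_{L_1/B}\otimes\det\bT_{L_2/B}\otimes(\det\bT_M)^{-1}$.
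After scaling by a universal constant this is an orientation of $L_1\cap L_2$ (cf.\ \cite{ABB}).

\subsection{Construction of the Device}

\subsubsection{}\label{t:device}
\begin{theorem}
There are a smooth affine scheme $W$ of pure dimension $w$, a function $f$ on $W$, and an oriented $f$-Lagrangian $A\to M\times W$ over $W$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The map $a\colon A\to M$ is smooth of pure relative dimension $e$. The map $A\to W$ identifies the truncation of $A$ with $\Crit(f)$, and $f$ vanishes on $A_\red$.
\item For $\cF\in D^b_c(M)$ there are maps $\sigma^*\colon H^*(A,a^*\cF)\to H^*(M,\cF)$ which are natural in $\cF$, preserve cup products, and satisfy $\sigma^*a^*=\mathrm{id}$.
\item Put $W_\pm=\{\pm\re f\ge0\}$. For some orientation of the d-critical locus $M$, the perverse sheaf $\varphi$ of \cite{BBDJS} satisfies
$\omega_{W_\pm}|_A\cong a^*\varphi[w+e]$.
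\end{enumerate}
\end{theorem}

The proof takes up the rest of this section.

\subsubsection{}
Fix $k\ge2\dim M+4$, where $\dim M$ is the dimension of the truncation. Choose Jouanolou devices $U\to\bP$ and $G\to\mathrm{Gr}(k,2k)$, and let $\cU$ be the tautological rank $k$ bundle on $G$. Using its zero section, form the closed immersion
\[ M_1=(M\times_\bP U)\times G\ \hookrightarrow\ U_1=U\times\operatorname{Tot}(\cU) \]
of affine derived schemes. As $\bT_M$ has amplitude $[0,1]$, we have $\bT_{M_1/U_1}=E[-1]$ for a vector bundle $E$.

Let $J$ be the fibre of $\cO(U_1)\to\cO(M_1)$. The map $\cO(U_1)\to H^0\cP(M_1/U_1)$ extends to a map of exact sequences
\[ \big(H^0J\to\cO(U_1)\to H^0\cO(M_1)\to0\big)\longrightarrow\big(H^0E^*\to H^0\cP(M_1/U_1)\to H^0\cO(M_1)\big). \]
The first component is surjective and the last is the identity, so the middle one is surjective. Hence there are $f_0\in\cO(U_1)$ and a path $\theta\simeq f_0$ in $\cP(M_1/U_1)$.

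Choose $g_1,\dots,g_m\in H^0J$ generating $E^*$. They define a map of pairs $(U_1,M_1)\to(\bA^m,0)$. Let $H$ be the affine space of quadratic forms $h$ on $\bA^m$, and put
\[ W_0=U_1\times H,\qquad A_0=M_1\times H,\qquad f=f_0+h(g_1,\dots,g_m). \]
The complex $\cP(0\times H/\bA^m\times H)$ is the ring of the first infinitesimal neighbourhood of $0\times H$, on which the universal quadratic form vanishes. Pulling back gives a path $f_0\simeq f$, and so a path $\theta\simeq f$ in $\cP(A_0/W_0)$.

\subsubsection{}\label{s:local}
We determine where this path is Lagrangian. Locally, $\cO_{A_0}$ is the Koszul algebra $\cO_{W_0}[y_1,y_2,\dots]$ of a section $s=(s_j)$ of $E$, with $\partial y_j=s_j$. In this model $\cP(A_0/\bC)\to\cP(A_0/W_0)$ is the surjection of complexes which kills $\Omega_{W_0}$. So $\theta$, together with its path to $f$, is represented by a cocycle $(f,\sum y_j\beta_j)$ with $\beta_j\in\Omega_{W_0}$. The cocycle condition is
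\begin{equation}\label{e:df}
df=\textstyle\sum_js_j\beta_j .
\end{equation}
The $2$-form of $\theta$ is $\pm\sum dy_j\wedge\beta_j$ modulo the $y_j$, and the isotropic structure is its strict vanishing relative to $W_0$.

At a point of $A_0$ over $x\in M$, put
\[ \alpha=ds\colon T_{W_0}\to E,\qquad\gamma=(\beta_j)\colon T_{W_0}\to E^*, \]
and let $T_a\subset\ker\alpha$ be the tangent space of the fibre over $x$. Then $\bT_{M,x}=[T_{W_0}/T_a\to E]$, and the two terms have equal rank. By \eqref{e:df}, the Hessian of $f$ is $\langle\gamma(-),\alpha(-)\rangle$. It is symmetric, so it descends to a form $b$ on $R=\operatorname{im}\alpha$, and $\gamma$ maps $\ker\alpha$ to $(\coker\alpha)^*$. This last map is the symplectic pairing of $H^0(\bT_{M,x})$ with $H^1(\bT_{M,x})$. It is therefore surjective with kernel $T_a$.

The Lagrangian condition asks that $\gamma\colon T_{W_0}/T_a\to E^*$ be invertible. By the above, this holds exactly when $b$ is nondegenerate.

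\subsubsection{}
Let $A_1\subset A_0$ be this locus. It is the nonvanishing locus of $\det\gamma$, so it is affine. Let $A\to A_1$ be the double cover of orientations. The \'etale map $A\to A_0$ of affine schemes extends to an \'etale map $W\to W_0$ of affine schemes with $A=A_0\times_{W_0}W$.

Along $A$ the forms $\beta_j$ are linearly independent. By \eqref{e:df}, the partial derivatives of $f$ then generate the ideal $(s_j)$. So the truncation of $A$ is open and closed in $\Crit(f)$, and we shrink $W$ to remove the rest. On $A_\red$, the function $f$ is that of $\theta$, which vanishes. This proves (a).

\subsection{Cohomology of the Device}

\subsubsection{}
\begin{lemma}
Each fibre $A_x$ is connected and simply connected. The monomials of degree less than $k$ in the classes $c_{2i}(\cU)\in H^{4i}(A)$ form a basis of $H^{<k}(A_x)$.
\end{lemma}

\begin{proof}
Over $x$ we have $R=R_x\oplus\cU$, where $R_x$ is the image of $T_x\bP$ in the normal space of $M\subset\bP$. Write $r\ge k$ for its rank. The $dg_i$ embed $R$ in $\bC^m$, and $b$ is the sum of $2h|_R$ and a term independent of $h$. So $(A_1)_x$ is an iterated affine bundle over the space of pairs consisting of a point of $\mathrm{Gr}(k,2k)$ and a nondegenerate form on $R_x\oplus\cU$.

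By \S\ref{s:local}, $\det\gamma$ is $\det b$ times a constant depending on $x$. Thus $A_x\to(A_1)_x$ is the orientation cover of $(R,b)$, and $A_x$ is the homotopy pullback of
\[ \mathrm{Gr}(k,2k)\longrightarrow BU(r)\longleftarrow BSO(r). \]
The first map is $2k$-connected, so $A_x\to BSO(r)$ is too. Finally, $BSO(r)$ is simply connected, and its rational cohomology below degree $r$ is freely generated by Pontryagin classes.
\end{proof}

\subsubsection{}
Put $\cK=a_!\bQ[2e]$. Since $a$ is smooth, $H^j(A,a^*\cF)=\operatorname{Hom}(\cK,\cF[j])$. Cup products are induced by the map $c\colon\cK\to\cK\otimes\cK$ coming from the diagonal of $A$ over $M$. The stalk of $\cK$ at $x$ computes the homology of $A_x$. The monomials $\mathsf m$ of the lemma therefore give a map
\[ \chi\colon\cK\to\bigoplus_{\deg\mathsf m<k}\bQ[\deg\mathsf m] \]
whose fibre lies in degrees $\le-k$. The same is true of $\chi\otimes\chi$. The cohomological dimension of $M$ is at most $2\dim M$, so both maps are bijective on $H^0(M,-)$.

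Let $\sigma\colon\bQ\to\cK$ be the unique lift of the inclusion of the summand $\mathsf m=1$, and let $\sigma^*$ be composition with $\sigma$. It is natural and satisfies $\sigma^*a^*=\mathrm{id}$. It kills every monomial $\mathsf m\neq1$: by definition if $\deg\mathsf m<k$, and because $H^{\deg\mathsf m}(M)=0$ otherwise. The $(\mathsf m,\mathsf m')$-component of $(\chi\otimes\chi)c\sigma$ is $\sigma^*(\mathsf m\mathsf m')$, so
$(\chi\otimes\chi)c\sigma=(\chi\otimes\chi)(\sigma\otimes\sigma)$.
Hence $c\sigma=\sigma\otimes\sigma$. This proves (b).

\subsubsection{}
The complexes $\omega_{W_\pm}|_A[-w]$ are the perverse vanishing cycle sheaves of $\pm f$. They are isomorphic, by rotating the half-plane. The path $\theta\simeq f$ shows that $(W,f)$ is a critical chart for the d-critical structure pulled back from $M$.

Choose an orientation of $M$, with perverse sheaf $\varphi'$. By \cite[Proposition 4.5]{BBBJ}, $a^*\varphi'[e]$ is the perverse sheaf of $A$. By \cite[Theorem 6.9]{BBDJS}, this is the vanishing cycle sheaf of $f$ twisted by a $\mu_2$-torsor. The torsor descends to $M$, since $a$ is smooth with connected and simply connected fibres. Twisting the orientation of $M$ by it proves (c), and completes the proof of Theorem \ref{t:device}. \qed

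\section{Gluing of Lagrangians}\label{sec:gluing}

\subsection{Real Virtual Pullback}

\subsubsection{}\label{s:park}
Let $B$ be a smooth quasi-projective scheme. Let $g\colon Z\to B$ be an oriented $u$-locked $(-2)$-shifted symplectic fibration with quasi-projective truncation and $\rk\bT_{Z/B}=\rho$. Choose:
\begin{itemize}
\item a closed embedding of the truncation of $Z$ in a scheme $P$ which is smooth over $B$ of relative dimension $p$;
\item a self-dual resolution $\bT_{Z/B}=[K\to V\to K^*]$ on the truncation, with $(V,q)$ an oriented orthogonal bundle \cite[Proposition 4.1]{OT1}.
\end{itemize}
Adding an acyclic complex, we make $\rk K$ divisible by $4$, so that it does not affect any signs. Let $C$ be the normal cone of $Z$ in $P$. The intrinsic normal cone $\fC=[C/T_{P/B}]$ lies in $[V/K]$; let $C'\subset V$ be its preimage. The function $q|_{C'}$ descends to $\fC$, and so defines a function $q$ on $C$. We use the following results of Park.

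\begin{enumerate}[label=(P\arabic*)]
\item A locked form is a function on the deformation space, equal to the quadratic function of the form on the special fibre \cite[Definition A]{Par2}. Thus on the deformation to the normal cone $\cD\to P\times\bA^1_t$, the function $u/t^2$ extends to a regular function $F$ with $F|_C=q$.
\item If $u=0$ and $\rho$ is even, the square root virtual pullback is $\sqrt{g^!}[B]=\sqrt e(V,\mathsf t)[C']$, where $\mathsf t$ is the tautological section. It commutes with smooth base change. Suppose that $Z\leftarrow\Gamma\xrightarrow{\nu}Z'$ is an oriented Lagrangian correspondence over $B$ between two such fibrations $g,g'$, that $\nu$ is quasi-smooth, and that $\Gamma\to Z$ is an isomorphism on truncations. Then $\sqrt{g^!}=\nu^!\sqrt{g'^!}$ \cite[Theorem C]{Par2}.
\end{enumerate}

\subsubsection{}
Return to general $u$ and $\rho$. Let $B_+,P_+,C_+,C'_+$ be the closed subsets where $\re u\ge0$ or $\re q\ge0$, and write $\pi$ for the projections to $Z$. We define a morphism
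\[ g^\bR\colon g^*\omega_{B_+}\longrightarrow\omega_Z[-\rho] \]
as the composite of three maps.

First, by (P1) the closed subset $\cD_+=\{t\in\bR_{\ge0},\ \re F\ge0\}$ of $\cD$ is the union of $C_+$ and $P_+\times\bR_{>0}$. Its boundary map, pushed forward to $P$ and restricted to $Z$, is a morphism
\[ g^*\omega_{B_+}[2p]=\omega_{P_+}|_Z\longrightarrow\pi_*\omega_{C_+}. \]

Second, $C\times_\fC C'$ is a $K$-torsor over $C$ and a $T_{P/B}$-torsor over $C'$, compatibly with $q$. This gives
\[ \pi_*\omega_{C_+}[2\rk K]\cong\pi_*\omega_{C'_+}[2p]. \]

Third, write $V=V_\bR\oplus iV_\bR$ with $q$ positive definite on the oriented real bundle $V_\bR$. Since $\re q(x+iy)=|x|^2-|y|^2$, the section $\re\mathsf t$ of $V_\bR$ over $C'_+$ vanishes only on $Z$. Cap product with its localized Euler class gives
\[ \pi_*\omega_{C'_+}\longrightarrow\omega_Z[\rk V]. \]
The shifts add up correctly because $\rho=2\rk K-\rk V$.

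\subsubsection{}\label{l:real}
\begin{lemma}
Use pulled back choices for base changes and product choices for products.
\begin{enumerate}[label=(\roman*)]
\item The map $g^\bR$ commutes with smooth base change.
\item Up to a universal sign, $g_1^\bR\boxtimes g_2^\bR$ is the composite of $(g_1\times g_2)^\bR$ with the map induced by the inclusion $B_{1+}\times B_{2+}\subset(B_1\times B_2)_+$.
\item Let $\rho$ be even, let $B'\subset B$ be a smooth closed subscheme on which $u=0$, and let $g'\colon Z'\to B'$ be the base change. Regard $[B']$ as a cohomology class of $\omega_{B_+}$ with supports in $B'$. Then $g^\bR[B']\doteq\sqrt{g'^!}[B']$ in $H^{BM}_*(Z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the three steps commutes with smooth base change, which gives (i).

For (ii), let $j\colon\bR_{>0}\to\bR_{\ge0}$ be the inclusion. Since $\bQ=j_*\bQ$, the complex $t^!\bQ$ on $\cD_+$ is the pushforward of its restriction to $t>0$. The first step is then the base change map from $t^!\bQ|_{t=0}$ to the dualizing complex of the fibre. Such maps commute with exterior products over $\bR_{\ge0}$ and with closed embeddings. The deformation space of the product is $\cD_1\times_{\bA^1}\cD_2$, with function $F_1+F_2$. So the first step is multiplicative. The second step is also multiplicative, and the third is so by the product formula for Euler classes.

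For (iii), the construction is natural for closed subsets of $B_+$. The first step sends $[B']$ to the class of the normal cone of $Z'$ in $P\times_BB'$. The second sends this to the class of the corresponding isotropic cone in $V|_{Z'}$. It remains to know that, for an isotropic section $\mathsf t$, the operation $\sqrt e(V,\mathsf t)$ becomes cap product with $e(V_\bR,\re\mathsf t)$ in homology.

This comparison is due to Oh--Thomas \cite{OT2}; here is a proof which needs no compactness. Both operations commute with proper pushforward. Blowing up, we may assume that the cycle is a variety on which either $\mathsf t=0$, or $\mathsf t$ is the canonical section of an isotropic line subbundle $\ell=\cO(\Delta)$. In the first case the claim is that $\sqrt e(V)$ is the Euler class of $V_\bR$ \cite{OT1}. In the second case, $\sqrt e(V,\mathsf t)$ gives $\sqrt e(\ell^\perp/\ell)\cap[\Delta]$ \cite{KP}. Also $V_\bR\cong\ell\oplus(\ell^\perp/\ell)_\bR$, with $\re\mathsf t$ corresponding to $(\mathsf t,0)$. So the second case follows from the first.
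\end{proof}

\subsection{The Gluing Theorem}

\subsubsection{}\label{t:glue}
Put $T=\mathbb G_m^N$ and $\fB_N=[\bA^N/T]$. An oriented $0$-Lagrangian $L$ over some $\fB_N$ is \textit{admissible} if $\bT_{L/\fB_N}$ has constant rank $v(L)$, the truncation of $L$ is a proper Deligne--Mumford stack, and the truncation $Q$ of $L\times_{\fB_N}\bA^N$ is quasi-projective with a $T$-linearized ample bundle.

Let $L_-,L_+$ be admissible with $v(L_-)+v(L_+)$ even. Then $L_-\cap L_+=L_-\times_ML_+$ is an oriented $0$-locked fibration over the product of the bases. Let $[L_-\cap L_+]^\vir$ be the square root virtual pullback \cite{Par1} of the fundamental class of this product. Let $\iota\colon L_-\cap L_+\to L_-\times L_+$ be the inclusion.

\begin{theorem}
There are an element $\delta\in H^*(M,\varphi)^{\otimes2}$ of degree zero and, for each admissible $L$, maps $\Phi_L^\pm\colon H^j(M,\varphi)\to H_{v(L)-j}(L)$, such that for all $L_-,L_+$ as above
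\[ \iota_*[L_-\cap L_+]^\vir=\pm(\Phi^-_{L_-}\otimes\Phi^+_{L_+})(\delta). \]
The sign depends only on $v(L_-)$ and $v(L_+)$.
\end{theorem}

For the proof, fix the data of Theorem \ref{t:device}, including the isomorphisms in (c).

\subsubsection{}\label{s:mu}
We first work with schemes. Let $L$ be an oriented $0$-Lagrangian with quasi-projective truncation over a smooth quasi-projective scheme $S$. Write $r\colon L\to M$ for the projection and $v=\rk\bT_{L/S}+2\dim S$. Over $S\times W$ we have the fibrations
\[ g_-\colon L\cap A\to S\times W,\qquad g_+\colon A\cap L\to S\times W . \]
Both have total space $L\times_MA$ and rank $\rk\bT_{L/S}+e-w$, and $g_\pm$ is $(\pm f)$-locked. By Theorem \ref{t:device}(c), a shift of $g_\pm^\bR$ is a map from the pullback of $\varphi$ to the pullback of $\omega_L[-v]$. By adjunction and smooth base change, it is a class
\[ \mu_L^\pm\in H^0(A,a^*\cF_L),\qquad\cF_L=\mathcal Hom\big(\varphi,r_*\omega_L[-v]\big). \]
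Applying $\sigma^*$ gives morphisms $\sigma^*\mu_L^\pm\colon\varphi\to r_*\omega_L[-v]$ on $M$.

\subsubsection{}
Equip $W\times W$ with the function $-f(x)+f(y)$. By the Thom--Sebastiani theorem \cite{Mas}, the natural map
\begin{equation}\label{e:TS}
\omega_{W_-}\boxtimes\omega_{W_+}\longrightarrow\omega_{(W\times W)_+}
\end{equation}
is an isomorphism on $f^{-1}(0)\times f^{-1}(0)$. The diagonal of $W$ lies in $(W\times W)_+$, and its fundamental class is a cohomology class of the right-hand side with supports in the diagonal. Restrict it to $A\times A$ and invert \eqref{e:TS}. Since $\Delta_A^!(a\times a)^*=a^*\Delta_M^![-2e]$, we obtain
\[ \delta_A\in H^0\big(A,a^*\Delta_M^!(\varphi\boxtimes\varphi)\big). \]
Let $\delta$ be the image of $\sigma^*\delta_A$ in $H^0(M\times M,\varphi\boxtimes\varphi)$.

\subsubsection{}
Let $L_\pm$ over $S_\pm$ be as in \S\ref{s:mu}, with $v=v_-+v_+$ even. Put $S=S_-\times S_+$ and $L=L_-\cap L_+$, with $r\colon L\to M$ and with $[L]^\vir$ the square root virtual pullback of $[S]$. Base change gives $\Delta_M^!(r_{-*}\omega_{L_-}\boxtimes r_{+*}\omega_{L_+})=r_*\omega_L$. So evaluation is a morphism
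\[ \cF_{L_-}\otimes\cF_{L_+}\otimes\Delta_M^!(\varphi\boxtimes\varphi)\longrightarrow r_*\omega_L[-v], \]
and its formation commutes with $a^*$. We denote the resulting products by a dot. We claim that
\begin{equation}\label{e:onA}
\mu_{L_-}^-\cdot\mu_{L_+}^+\cdot\delta_A\doteq a^*[L]^\vir\qquad\text{in }H^{BM}_{v+2e}(L\times_MA).
\end{equation}

By Lemma \ref{l:real}(ii) and the definition of $\delta_A$, the left-hand side is $(g_-\times g_+)^\bR[S\times\Delta_W]$ up to a universal sign. By Lemma \ref{l:real}(iii), this is the virtual pullback of $[B]$, $B=S\times W$, along the $0$-locked fibration
\[ Z=(L_-\cap A)\times_B(A\cap L_+)\longrightarrow B. \]
Here $L_-$, $A$ and $L_+$ have been pulled back to Lagrangians over $B$. Their triple intersection gives a correspondence
\[ Z\longleftarrow L\times_MA\xrightarrow{\ \nu\ }L\times W . \]
It is Lagrangian by Ben-Bassat's theorem that a triple Lagrangian intersection is Lagrangian in the product of the pairwise ones \cite[Theorem 3.1]{Ben}. The proof there is a computation with tangent complexes and applies over $B$.

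The correspondence respects the locked forms, since the path from $L_-$ to $A$ followed by the path from $A$ to $L_+$ is the path from $L_-$ to $L_+$. It respects orientations up to a universal sign. Indeed, each of the three Lagrangians occurs twice in the product, and the orientation induced by the correspondence is the product of their three isomorphisms $(\det\bT)^2\cong\det\bT_M$.

The left leg is a base change of $A\to A\times_WA$, so it is an isomorphism on truncations. The right leg is a base change of $A\to M\times W$, which is quasi-smooth because both sides are smooth over $M$. By (P2), our class is $\nu^!([L]^\vir\times[W])$. The composite $A\to M\times W\to M$ is $a$, so this equals $a^*[L]^\vir$. This proves \eqref{e:onA}.

Now apply $\sigma^*$. By Theorem \ref{t:device}(b),
\begin{equation}\label{e:onM}
\sigma^*\mu^-_{L_-}\cdot\sigma^*\mu^+_{L_+}\cdot\sigma^*\delta_A\doteq[L]^\vir\qquad\text{in }H^{BM}_v(L).
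\end{equation}

\subsubsection{}
Finally let $L$ be admissible. Put
\[ S_l=\big(\bA^N\times(\bA^l\setminus0)^N\big)/T,\qquad L_l=L\times_{\fB_N}S_l . \]
Then $L_l\to S_l$ is as in \S\ref{s:mu}. We make the choices of \S\ref{s:park} $T$-equivariantly on $Q\times_MA$ and pull them back for each $l$. By Lemma \ref{l:real}(i) and naturality of $\sigma^*$, the classes $\sigma^*\mu^\pm_{L_l}$ for two values $l,l'$ agree over $S_l\times_{\fB_N}S_{l'}$.

The map $L_l\to L$ is a bundle with $(2l-2)$-connected fibres. For $l\gg0$ these classes are therefore pulled back from unique morphisms $r^*\varphi\to\omega_L[-v(L)]$ on $L$. Let $\Phi_L^\pm$ be the induced maps on cohomology.

For the same reason, and since virtual pullback commutes with smooth base change, \eqref{e:onM} holds for admissible $L_\pm$. Pushing forward along $\iota$ forgets the support condition on $\sigma^*\delta_A$, and gives Theorem \ref{t:glue}. \qed

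\section{Background}\label{sec:background}

\subsection{Hilbert Stacks on Expansions}

\subsubsection{}\label{s:LW}
Let $\fA$ be the stack of expansions of a pair. We use the following from Li--Wu \cite{LW}.

A stable subscheme is normal to the singular and boundary divisors of its expansion and has finitely many automorphisms. In particular, its structure sheaf is perfect and it meets these divisors in finite schemes.

The stacks $L_{\beta,n}(Y)$ are proper Deligne--Mumford stacks over $\bC$, and $\cM$ is proper over the base curve. The stack $\cM$ maps to a smooth one-dimensional stack $\fE$ of weighted expansions. The special fibre of $\fE$ is a sum of smooth divisors, each \'etale over $\fA\times\fA$. These divisors are indexed by the splittings of the Hilbert polynomial, and their preimages are the disjoint unions of the corresponding $\cM_\eta$.

\subsubsection{}\label{s:CZZ}
Regard ideal sheaves $I$ as perfect complexes with trivialized determinant. This gives derived enhancements of all these stacks, with relative tangent complex $\RHom(I,I)_0[1]$. By \cite[Theorems 1.1--1.3]{CZZ}:\footnote{There the base curve is $\bA^1$. The statements are \'etale local on the base, and they are proved there for arbitrary CY degenerations and log CY pairs.}
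\begin{enumerate}[label=(C\arabic*)]
\item $\cM\to\fE$ is $(-2)$-shifted symplectic and its intrinsic normal cone is isotropic. Given an orientation, it therefore has a square root virtual pullback \cite{Par1}, which commutes with Gysin maps and with pushforward along closed embeddings.
\item $M=\Hilb^d(D)$ is $(-1)$-shifted symplectic, and $L_{\beta,n}(Y)\to M\times\fA$ is Lagrangian over $\fA$.
\end{enumerate}
These structures come from the AKSZ construction, and on tangent complexes they are given by Serre duality.

A perfect complex on a union of two expansions along $D$ is a pair of complexes identified over $D$. The volume form of the union is glued from logarithmic forms with opposite residues. The AKSZ construction turns such a gluing into a Lagrangian intersection \cite{Cal,CHS}. Hence:
\begin{enumerate}[label=(C\arabic*),start=3]
\item $\cM_\eta\simeq L_-\cap L_+$ as $(-2)$-shifted symplectic fibrations over $\fA\times\fA$.
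\end{enumerate}

\subsubsection{}\label{s:Mhilb}
The derived scheme $M$ is quasi-smooth. For $m\gg0$ the line bundle $\det R\Gamma(I(m))^{-1}$ on $M$ is very ample on the truncation. By Serre vanishing, the sections of a high power lift to $M$, so $M$ embeds in a projective space.

Negatively shifted closed forms over $\bC$ are exact \cite{Par2}, so the symplectic form comes from some $\theta\in\cP(M/\bC)$. The function underlying $\theta$ is locally constant on the projective scheme $M_\red$, and we subtract it. This provides the first two items of \S\ref{s:M}.

\subsection{Quotient Presentations and Exactness}

\subsubsection{}\label{l:quot}
\begin{lemma}
For $L=L_{\beta,n}(Y)$, the map $L\to\fA$ factors through an \'etale map $\fB_N\to\fA$ for some $N$, and the truncation $Q$ of $L\times_{\fB_N}\bA^N$ is quasi-projective with a $T$-linearized ample bundle.
\end{lemma}

\begin{proof}
Pull back a polarization from $Y$. For a stable subscheme $Z$, give each bubble $\Delta$ of its expansion the weight $\chi(\cO_{Z\cap\Delta}(m))-d$.

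This weight is positive for $m\gg0$. That is clear if $Z\cap\Delta$ has positive degree. Otherwise $Z\cap\Delta$ lies in the product of $\bP^1$ with a finite subscheme of $D$, and its structure sheaf pushes forward to a globally generated sheaf of rank $d$ on $\bP^1$. Such a sheaf has $\chi\ge d$, with equality only if it is a trivial bundle. In that case $Z\cap\Delta$ is a product, contrary to stability. As $L$ is of finite type, one $m$ works for all $Z$.

Label each singular divisor by the total weight of the bubbles beyond it. The labels are strictly monotone along the expansion and lie in $\{1,\dots,N\}$ for some fixed $N$. By flatness they are locally constant wherever the divisor persists.

The stack of expansions with such a labelling is $\fB_N$. It is \'etale and representable over $\fA$, and its universal family is the quotient of the standard model $Y[N]\to\bA^N$ \cite{ACFW}. So we have constructed a section of the \'etale map $L\times_\fA\fB_N\to L$, and this section is an open immersion. Normality and stability are open conditions, so $Q$ is open in the relative Hilbert scheme of $Y[N]\to\bA^N$. Finally, $Y[N]$ is an iterated equivariant blow-up of $Y\times\bA^N$, so it has a linearized ample bundle.
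\end{proof}

\subsubsection{}\label{l:exact}
\begin{lemma}
The Lagrangian structure on $L_{\beta,n}(Y)$ comes from that of a $0$-Lagrangian over $\fB_N$.
\end{lemma}

\begin{proof}
The Lagrangian structure is a nullhomotopy of the image of $\theta$ in $F^2\DR(L/\fB_N)[1]$. Equivalently, it is a lift of $\theta$ to a point $\lambda$ of $\DR(L/\fB_N)$. A nullhomotopy of $\lambda$ gives the required path $\theta\simeq0$, so we must show that $\lambda$ vanishes in $H^0$.

Embed $Q$ equivariantly in a scheme $P$ smooth over $\bA^N$. By \cite{Bha} (see also \cite{Par2}), the pullback of $\DR(L/\fB_N)$ to $\bA^N$ is computed by the relative de Rham complex of the formal completion of $P$ along $Q$. This complex lies in degrees $\ge0$. So the class of $\lambda$ is determined by a $T$-invariant formal function on $P$ which is killed by all vector fields tangent to the fibres over $\bA^N$.

These vector fields and those of the $T$-action span the tangent bundle where no coordinate $t_i$ vanishes. Hence $t_1\cdots t_N\,d\lambda=0$, so $d\lambda=0$ and $\lambda$ is locally constant. On $Q_\red$ it is the function underlying $\theta$, which is zero.
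\end{proof}

\section{Orientations}\label{sec:or}

\subsection{A Moving Lemma}

\subsubsection{}
Two curves in a fourfold are expected to meet in codimension two. We use this to trivialize the determinant of cohomology of their tensor product, by a version of Chow's moving lemma.

In this subsection we work analytically over a reduced base $B$. Let $p\colon X\to B$ be a family of expansions of the fibres of $\cX$, a family of expansions of a log CY pair, or $D\times B$. In the first two cases let $\Sigma\subset X$ be the union of the singular and boundary divisors of the fibres. In the third let $\Sigma=X$. The \textit{strata} of $X_b$ are $X_b\setminus\Sigma_b$, of dimension $4$, and $\Sigma_b$, of dimension $3$.

A \textit{pair} $(P,G)$ consists of a perfect complex $P$ and a bounded coherent complex $G$ of finite Tor-dimension over $B$. We require that the fibres of their supports have dimension at most $1$ and meet $\Sigma_b$ in finite sets. Put
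\[ \lambda(P,G)=\det p_*(P\otimes G). \]
We also allow germs of pairs at an isolated point of $\supp P_b\cap\supp G_b$, for which $p_*$ means the contribution of that point.

\subsubsection{}\label{p:move}
\begin{proposition}
There is a unique system of trivializations $\tau(P,G)$ of the lines $\lambda(P,G)$ which
\begin{enumerate}[label=(\roman*)]
\item commutes with base change and with passing to germs,
\item is multiplicative for cofibre sequences in $P$, and
\item is the canonical trivialization when the supports are disjoint.
\end{enumerate}
Uniqueness holds for each fixed $G$ and its base changes. Moreover, $\tau$ is preserved by the isomorphisms induced by
\begin{enumerate}[label=(\roman*),start=4]
\item cofibre sequences in $G$, and moving a line bundle from $P$ to $G$;
\item the projection formula $\lambda(P,i_*G')\cong\lambda(i^*P,G')$, where $i$ is the inclusion of a copy of $D\times B$ in $\Sigma$, or of one of the two families of expanded pairs into which such a copy cuts $X$;
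\item exchanging $P$ and $G$, and Serre duality, when $G$ is perfect.
\end{enumerate}
\end{proposition}

We use Hartogs' theorem with parameters in the following form. Let $V$ be a ball, and let $\cK$ be a perfect complex on $B\times V$ whose support has codimension at least $2$ in each $\{b\}\times V$. Then the canonical trivialization of $\det\cK$ off the support extends uniquely to a trivialization on $B\times V$. We call its restriction to $B\times\{0\}$ the \textit{limit trivialization}. All complexes $p_*(P\otimes G)$ below have rank zero, so no Koszul signs occur.

\subsubsection{}\label{s:finite}
First consider a germ at an isolated point $z$ of the intersection. Near $z$ choose a family $\phi_v$, $v\in V$, of open embeddings over $B$, with $\phi_0=\mathrm{id}$, such that each map $v\mapsto\phi_v(z')$ is a submersion to the stratum through $z'$. Away from $\Sigma$, and on $D\times B$, translations in local coordinates will do. Near a singular divisor $X$ has the form $\{xy=t(b)\}\times\bC^3$, and we take
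\[ (x,y,\zeta)\mapsto(e^{v_0}x,e^{-v_0}y,\zeta+v'). \]
Near a boundary divisor we omit $y$.

Consider $p_*(\phi_v^*P\otimes G)$ on a neighbourhood of $(b,0)$ in $B\times V$. In each $\{b'\}\times V$, the two supports meet outside $\Sigma$ in codimension at least $4-1-1=2$, and inside $\Sigma$ in codimension at least $3$. Define $\tau(P,G)$ to be the limit trivialization.

Two families $\phi_v,\phi'_{v'}$ give the same result, since both are restrictions of the family $\phi_v\circ\phi'_{v'}$. Taking the product over the points of the intersection defines $\tau$ whenever the intersection is finite over $B$. Properties (i)--(iii) hold for these pairs, because they hold on the dense locus where the moved supports are disjoint.

\subsubsection{}\label{s:general}
For a general pair the fibres have dimension $4$. Call a finite morphism $\pi\colon X\to\bP^4\times B$ \textit{good} if, in each fibre:
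\begin{itemize}
\item at all but finitely many $z\in\supp G_b$, the map $\pi$ is \'etale and no other point of $\supp P_b$ has the same image;
\item $\pi(\supp P_b)\cap\pi(\Sigma_b)$ is finite.
\end{itemize}
These conditions say that certain closed analytic sets have finite fibres, so they are open in $b$. A general linear projection is good near a given $b$. Indeed, pick a point $z\notin\Sigma_b$ on each curve in the supports. The centre of projection has codimension $5$, so it avoids $X_b$, the tangent spaces at these points, and the cones from these points over $\supp P_b$ and over $\Sigma_b$.

A good $\pi$ is flat, since the fibres of $X$ are Cohen--Macaulay. For $g$ in a small ball around $1\in PGL_5$, we therefore have perfect complexes
\[ P_g=\pi^*g^*\pi_*P,\qquad P'=\operatorname{fib}(P_1\to P), \]
and each forms a pair with $G$. In every fibre, the supports of $P_g$ and $G$ are disjoint for $g$ outside codimension $2$. So $\lambda(P_1,G)$ has a limit trivialization. The support of $P'$ meets that of $G$ in finite sets, so $\lambda(P',G)$ is trivialized by \S\ref{s:finite}. Let $\tau_\pi(P,G)$ be the quotient of these two trivializations.

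For fixed $\pi$, this commutes with base change and is multiplicative in $P$. It agrees with \S\ref{s:finite} when the intersection is finite. In that case \S\ref{s:finite} applies to the family $P_g$, and gives the limit trivialization by (i) and (iii).

To see that $\tau_\pi$ is independent of $\pi$, let $\pi'$ be good for $P_1$. It is then good for $P$, for $P'$, and for $P_g$ with $g$ near $1$. By the previous paragraph, $\tau_{\pi'}(P_g,G)$ is canonical for general $g$, so $\tau_{\pi'}(P_1,G)$ is the limit trivialization. Also $\tau_{\pi'}(P',G)$ is that of \S\ref{s:finite}. Multiplicativity gives $\tau_{\pi'}(P,G)=\tau_\pi(P,G)$. Any two good maps admit a common $\pi'$ locally on $B$. So the $\tau_\pi$ glue to a system satisfying (i)--(iii).

\subsubsection{}
Each step in \S\S\ref{s:finite}--\ref{s:general} was forced by (i)--(iii), which proves uniqueness. Each isomorphism in (iv)--(vi) transports $\tau$ to a system of trivializations of $\lambda(P,G)$, for fixed $G$, which again satisfies (i)--(iii). For germs this uses that Serre duality with finite support is local. By uniqueness the transported system is $\tau$. This proves Proposition \ref{p:move}. \qed

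\subsection{Orienting the Hilbert Stacks}

\subsubsection{}\label{s:ordef}
Let $B$ be an \'etale chart of the reduced truncation of $\cM$, $L=L_{\beta,n}(Y)$ or $M$. Let $I$ be the universal ideal sheaf and $F=\cO/I$. Write $\langle F_1,F_2\rangle=\det\RHom_p(F_1,F_2)$.

The complex $\RHom_p(I,I)$ has a filtration with graded pieces
\[ \RHom_p(\cO,F)[-1],\qquad\RHom_p(\cO,\cO)\oplus\RHom_p(F,F),\qquad\RHom_p(F,\cO)[1]. \]
It is compatible with restriction, with twisting by a line bundle and with Serre duality. So is the splitting of $\RHom_p(I,I)$ into its trace and traceless parts. Cancelling $\langle\cO,\cO\rangle$, the relative tangent complex satisfies
\begin{equation}\label{e:detT}
\det\bT\cong\langle\cO,F\rangle\otimes\langle F,\cO\rangle\otimes\langle F,F\rangle^{-1}.
\end{equation}

Trivialize $\langle F,F\rangle=\lambda(F^\vee,F)$ by $\tau$, and apply Serre duality to $\langle F,\cO\rangle$. Let $\cN=\det p_*F$ on $M$. On $L$ put $\ell=\det p_*F$ and $\ell'=\det p_*F(-D)$, so that $\ell\otimes\ell'^{-1}=\cN$. Then \eqref{e:detT} becomes
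\[ o\colon\det\bT_{\cM/\fE}\cong\cO,\qquad o_L\colon\det\bT_{L/\fA}\cong\ell\otimes\ell'^{-1}=\cN,\qquad\kappa\colon\det\bT_M\cong\cN^2 . \]
These glue over the charts by Proposition \ref{p:move}(i). By GAGA, $\kappa$ is algebraic. It is the last item of \S\ref{s:M}.

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{t:or}]
We check three identities, treating the last factor of \eqref{e:detT} and the first two separately.

On $\cM$, Serre duality exchanges the first two factors, which were trivialized by this very pairing. It preserves $\tau$ by Proposition \ref{p:move}(vi). So the square of $o$ is the determinant of Serre duality, up to a universal constant. After rescaling, $o$ is an orientation. A holomorphic section of an algebraic $\mu_2$-torsor is algebraic.

On $L$, the isomorphism $(\det\bT_{L/\fA})^2\cong\det\bT_M$ comes from the triangle
\[ \RHom_p(I,I(-D))_0\to\RHom_p(I,I)_0\to\RHom_p(I|_D,I|_D)_0 \]
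and from Serre duality between its first two terms. On the last factor of \eqref{e:detT} it preserves $\tau$, by Proposition \ref{p:move}(iv)--(vi). On the first factor, the triangle is $p_*F(-D)\to p_*F\to p_*(F|_D)$, which gives $\ell\otimes\ell'^{-1}\cong\cN$. On the second factor it is the Serre dual of this triangle, which gives the same isomorphism again. So $o_L^2\doteq\kappa$. After rescaling, $o_L$ is an orientation in the sense of Definition \ref{d:lag}.

On $\cM_\eta$, the isomorphism $\det\bT\cong\det\bT_{L_-/\fA}\otimes\det\bT_{L_+/\fA}\otimes(\det\bT_M)^{-1}$ comes from the Mayer--Vietoris sequence. On the last factor it preserves $\tau$, by Proposition \ref{p:move}(iv) and (v). On the first factor, and on the Serre dual of the second, it comes from the sequences
\[ 0\to F\to F_-\oplus F_+\to F|_D\to0,\qquad0\to F_-(-D)\oplus F_+(-D)\to F\to F|_D\to0 \]
respectively. They identify $\det p_*F$ with $\ell_-\otimes\ell_+\otimes\cN^{-1}$ and with $\ell'_-\otimes\ell'_+\otimes\cN$. Up to a universal sign these identifications agree under $\ell_\pm=\ell'_\pm\otimes\cN$, as one sees from the filtration $F_-(-D)\oplus F_+(-D)\subset F\subset F_-\oplus F_+$. So $o\doteq o_{L_-}o_{L_+}\kappa^{-1}$.

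The ranks of all graded pieces used are determined by $n_-,n_+,d$, so the resulting sign depends only on these.
\end{proof}

\section{Degeneration}\label{sec:deg}

\subsection{Proof of the Formula}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{t:main}]
By \S\ref{s:Mhilb} and \S\ref{s:ordef}, $M=\Hilb^d(D)$ carries the data of \S\ref{s:M}. By Lemmas \ref{l:quot} and \ref{l:exact} and Theorem \ref{t:or}, each $L_{\beta,n}(Y)$ is an admissible Lagrangian. Its rank is
\[ \chi(\cO,F)+\chi(F,\cO)-\chi(F,F)=n+(n-d)-0=2n-d. \]
Theorem \ref{t:glue} now supplies $\varphi$, $\delta_d$ and $\Phi^\pm_{Y,\beta,n}$, without reference to any degeneration.

Given a degeneration, orient $\cM$ by Theorem \ref{t:or}. Let $[\cM]^\vir$ be the square root virtual pullback of $[\fE]$. Let $[\cM_\eta]^\vir$ be the part supported on $\cM_\eta$ of the virtual pullback of the corresponding divisor in $\fE$. By \S\ref{s:LW}, $i_0^![\fE]$ is the sum of these divisors. So (C1) gives \eqref{e:main1}.

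Virtual pullback is unchanged when the base is replaced by an \'etale one. By (C3) and Theorem \ref{t:or}, the class $[\cM_\eta]^\vir$ therefore equals $[L_-\cap L_+]^\vir$ up to a sign depending only on $n_-,n_+,d$. Theorem \ref{t:glue} gives \eqref{e:main2}.
\end{proof}

\subsubsection{}
Since $\cM$ is proper over the connected base curve, the integral of $\xi$ over $i_t^![\cM]^\vir$ does not depend on $t$. Evaluating it at $t=0$ with \eqref{e:main1} and \eqref{e:main2} proves the corollary.

\end{document}
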